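\documentclass[a4paper, reqno]{amsart}

\title{Cosets and $\mathcal W$-algebras of non-simply-laced type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\tom}{\widetilde{\omega}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

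\begin{abstract}
We extend the Goddard--Kent--Olive coset theorem to all simple Lie algebras $\g$. The level one affine vertex algebra of $\g$ is replaced by that of $\mathfrak{so}_{4n}$ in types $B_n$ and $C_n$, and by that of $E_8$ in types $F_4$ and $G_2$. At every irrational level, the diagonal coset is then a conformal extension of two principal $\W$-algebras of $\g$, or of four in type $G_2$, and we determine the branching rules of all Weyl modules. This gives the vertex algebra form of the relations $(ST)^4=1$ and $(ST)^6=1$ of non-simply-laced $S$-duality. At all but finitely many admissible levels, we obtain the corresponding theorem for the minimal series $\W$-algebras.
\end{abstract}

\maketitle

\section{Motivation and Results}\label{sec:intro}

Let $\g$ be a simple Lie algebra with Cartan subalgebra $\h$, dual Coxeter number $h^\vee$ and lacity $r$. We identify $\h$ with $\h^*$ so that long roots have square length $2$. Let $Q$ and $\check Q$ be the root and coroot lattices, and $P^+$ and $\check P^+$ the sets of dominant integral weights and coweights. We write $V^k(\g)$ and $\W^k(\g)$ for the universal affine vertex algebra and the principal $\W$-algebra at level $k$, and $L_k(\g)$ and $\W_k(\g)$ for their simple quotients. The BRST reduction of the Weyl module $\V^k_\lambda$, twisted by $\check\mu\in\check P^+$, is the $\W^k(\g)$-module $T^k_{\lambda,\check\mu}$ of Arakawa and Frenkel \cite{AF}.

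If $\g$ is simply-laced and $k$ is irrational, then
\begin{equation}\label{eq:ADE}
V^k(\g)\otimes L_1(\g)\simeq\bigoplus_{\lambda\in Q\cap P^+}\V^{k+1}_\lambda\otimes T^{k_1}_{\lambda,0},\qquad k_1+h^\vee=\frac{k+h^\vee+1}{k+h^\vee}.
\end{equation}
This coset theorem goes back to Goddard, Kent and Olive for $\mathfrak{sl}_2$ \cite{GKO} and is due to Arakawa, Creutzig and Linshaw in general \cite{ACL}. It fails for $r>1$, where the central charge of $L_1(\g)$ exceeds the rank. Creutzig and Nakatsuka \cite{CN} constructed an analogue $A[\g,k+1,1]$ of the right-hand side for every $\g$, and reproved \eqref{eq:ADE} by recognizing this algebra when $r=1$. In types $B$ and $C$ there are coset theorems involving orthosymplectic superalgebras \cite{CL,CGL}. These are the closest earlier results to the case $r=2$ below, but they are special to the classical types. We know of no earlier counterpart of \eqref{eq:ADE} for $F_4$ or $G_2$.

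$S$-duality suggests what to look for. In \cite{CG,FGa}, the isomorphism \eqref{eq:ADE} expresses the relation $(ST)^3=1$ in $PSL_2(\Z)$. For $r=2,3$ the duality group is a Hecke group in which $ST$ has order $4,6$ \cite{AKS}. One should therefore expect a chain of two or four $\W$-algebras in place of one, glued like the algebras attached to plumbed four-manifolds in \cite{FGu}. We prove that this is what happens.

Put $\kappa=k+h^\vee$ and define $m$ and $v_0,\dots,v_{m+1}$ by
\[
\begin{array}{c|c|l}
r&m&(v_0,\dots,v_{m+1})\\ \hline
1&1&(1,\ \kappa+1,\ \kappa)\\
2&2&(1,\ \kappa+1,\ 2\kappa+1,\ \kappa)\\
3&4&(1,\ \kappa+1,\ 3\kappa+2,\ 2\kappa+1,\ 3\kappa+1,\ \kappa).
\end{array}
\]
Write these polynomials as $v_i=u_i+d_i\kappa$. Odd indices will refer to $\g$ and even indices to its Langlands dual. With $\rho,\check\rho$ the Weyl vectors, we set
\[
\begin{array}{c|c|c|c|c|c}
&Q_i&\rho_i&n_i&k_i+h^\vee&T^i(\lambda,\lambda')\\ \hline
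i\text{ odd}&Q&\rho&r&v_i/v_{i+1}&T^{k_i}_{\lambda,\lambda'}\\[2pt]
i\text{ even}&\check Q&\check\rho&1&v_{i+1}/v_i&T^{k_i}_{\lambda',\lambda}
\end{array}
\]
so that $v_{i-1}+v_{i+1}=n_iv_i$. Let $V_\Lambda$ be the vertex algebra of the even lattice
\[
\Lambda=Q_1\oplus\dots\oplus Q_m,\qquad \langle l,l\rangle=\sum_{i=1}^m n_i(l_i,l_i)-2\sum_{i=1}^{m-1}(l_i,l_{i+1}).
\]
We show in Section \ref{sec:lattice} that $V_\Lambda$ contains $L_1(\g)$ and that
\[
V_\Lambda\simeq\begin{cases}L_1(\g)&\text{in types }ADE,\\ L_1(\mathfrak{so}_{4n})&\text{in types }B_n,\ C_n,\\ L_1(E_8)&\text{in types }F_4,\ G_2.\end{cases}
\]
The vector $x=(d_i\rho-\rho_i)_{1\le i\le m}\in\Lambda\otimes\Q$ is a Cartan current of $V_\Lambda$ commuting with $L_1(\g)$. Finally, put $\bW=\W^{k_1}(\g)\otimes\dots\otimes\W^{k_m}(\g)$.

\begin{theorem}\label{thm:main}
Let $\g$ be any simple Lie algebra and $k\in\C\setminus\Q$. There is an embedding $\bW\hookrightarrow V^k(\g)\otimes V_\Lambda$, commuting with the diagonal $V^{k+1}(\g)$, such that for every $\nu\in P^+$
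\[
\V^k_\nu\otimes V_\Lambda\simeq\bigoplus_{\lambda_1,\dots,\lambda_m}\V^{k+1}_{\lambda_1}\otimes T^1(\lambda_1,\lambda_2)\otimes\dots\otimes T^m(\lambda_m,\lambda_{m+1})
\]
as $V^{k+1}(\g)\otimes\bW$-modules. Here $\lambda_{m+1}=\nu$, and $\lambda_i$ runs over the dominant elements of $d_i\nu+Q_i$. The conformal vector of $V^{k+1}(\g)\otimes\bW$ is a conformal vector of $V^k(\g)\otimes V_\Lambda$. Its grading operator is $L_0-x_{(0)}$, where $L_0$ is the standard one.
\end{theorem}
\noindent
The proof is in Section \ref{sec:proof1}. For $r=1$ we have $x=0$ and recover \eqref{eq:ADE}. For $F_4$ the theorem gives
\[
V^k(F_4)\otimes L_1(E_8)\simeq\bigoplus_{\lambda\in P^+,\ \check\mu\in\check P^+}\V^{k+1}_\lambda\otimes T^{k_1}_{\lambda,\check\mu}\otimes T^{k_2}_{0,\check\mu}
\]
with $k_1+9=\frac{k+10}{2k+19}$ and $k_2+9=\frac{k+9}{2k+19}$. The shift of the grading is of the kind familiar from Urod algebras \cite{BFL,ACF}.

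\begin{corollary}\label{cor}
Let $k\in\C\setminus\Q$.\\
\textup{(i)} $\W^{k_i}(\g)$ is the commutant in $V^k(\g)\otimes V_\Lambda$ of $V^{k+1}(\g)$ and the Virasoro vectors of the other $m-1$ factors of $\bW$.\\
\textup{(ii)} The commutant of the last $m-1$ factors of $\bW$ is
\[
\bigoplus_{\lambda\in Q\cap P^+}\V^{k+1}_\lambda\otimes T^{k_1}_{\lambda,0},\qquad \frac1{k+1+h^\vee}+\frac1{k_1+h^\vee}=r.
\]
\textup{(iii)} There is an embedding $\W^{k+1}(\g)\otimes\bW\hookrightarrow\W^k(\g)\otimes V_\Lambda$ such that, for $\nu\in P^+$ and $\check\mu\in\check Q\cap\check P^+$,
\[
T^k_{\nu,\check\mu}\otimes V_\Lambda\simeq\bigoplus_{\lambda_1,\dots,\lambda_m}T^{k+1}_{\lambda_1,\check\mu}\otimes T^1(\lambda_1,\lambda_2)\otimes\dots\otimes T^m(\lambda_m,\nu).
\]
\end{corollary}
\begin{proof}
The translation operator is injective on $\V^{k+1}_\lambda$ and on $T^i(\lambda,\lambda')$ unless the labels vanish. This gives (i) and (ii). For (iii), apply the $\check\mu$-twisted BRST reduction for the diagonal action. By \cite[Theorem 7.1]{ACF}, this reduction commutes with tensoring by an integrable module, up to the spectral flow of that module by $\check\mu$. The flow preserves the isomorphism class of $V_\Lambda$, since the image of $\check\mu$ lies in $\Lambda$ by \eqref{eq:roots} below.
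\end{proof}

For $r>1$, the decomposition in (ii) is that of $A[\g,k+1,1]$. Part (iii) is the Hecke relation: it ties together $m+2$ principal $\W$-algebras, and $m+2$ is the order of $ST$.

Now let $k$ be admissible, and write $\kappa=p/q$ with $p,q$ coprime positive integers. Let $\vartheta$ be the highest root if $(q,r)=1$ and the highest coroot otherwise. Let $\mathcal A_i$ be the finite set of dominant $\lambda\in Q_i$ with $(\lambda+\rho_i,\vartheta)<qv_i$. We write $L_{k+1}(\lambda)$ for the simple quotient of $\V_\lambda^{k+1}$, and $\mathbf L^i(\lambda,\lambda')$ for the simple highest weight $\W^{k_i}(\g)$-module with labels $\lambda,\lambda'$, see Section \ref{sec:W}.

\begin{theorem}\label{thm:adm}
For all but finitely many admissible levels $k$, the levels $k_i$ are non-degenerate admissible and $L_k(\g)\otimes V_\Lambda$ is a finite extension of $L_{k+1}(\g)\otimes\W_{k_1}(\g)\otimes\dots\otimes\W_{k_m}(\g)$, with
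\[
L_k(\g)\otimes V_\Lambda\simeq\bigoplus_{\lambda_i\in\mathcal A_i}L_{k+1}(\lambda_1)\otimes\mathbf L^1(\lambda_1,\lambda_2)\otimes\dots\otimes\mathbf L^m(\lambda_m,0).
\]
\end{theorem}
\noindent
This is proved in Section \ref{sec:proof2}. We expect that no admissible level has to be excluded, but our argument does not show this.

As in \cite{CN}, we construct an extension of $\W$-algebras first and then identify it with the help of its character. Both steps are carried out in a free field algebra, where the method of \cite{ACL} describes the coset as a kernel of screening operators. The Miura image of $\bW$ does not lie in this kernel when $r>1$. We deform it, by iterating the construction of \cite{BFL} along each simple root and showing that there are no obstructions in the other directions. An inner automorphism then moves the deformed algebra into the coset.

\section{Free field realization of the coset}

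Until Section \ref{sec:proof2} we assume $k\notin\Q$, so that all ratios $v_i/v_{i+1}$ are irrational. Let $\alpha_j$ be the simple roots, $W$ the Weyl group, $s_j$ the simple reflections and $\varepsilon$ the sign character. On a label with index $i$, the dot action is $w\cdot\lambda=w(\lambda+\rho_i)-\rho_i$.

\subsection{Principal $\W$-algebra}\label{sec:W}
For $1\le i\le m$, let $\pi^i$ be the Heisenberg vertex algebra of $\h$ with the form $(\ ,\ )/v_iv_{i+1}$. Let $\lambda,\lambda'$ be integral labels with indices $i,i+1$, so that one is a weight and the other a coweight. We write $\pi^i(\lambda,\lambda')$ for the Fock module of momentum $v_{i+1}\lambda-v_i\lambda'$. This momentum vanishes only if $\lambda=\lambda'=0$. Let $\omega^i\in\pi^i$ be the conformal vector for which this module has lowest weight
\begin{equation}\label{eq:h}
h^i(\lambda,\lambda')=\frac{|v_{i+1}(\lambda+\rho_i)-v_i(\lambda'+\rho_{i+1})|^2-|v_{i+1}\rho_i-v_i\rho_{i+1}|^2}{2v_iv_{i+1}}.
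\end{equation}
The decomposition $\h=\C\alpha_j\oplus\alpha_j^\perp$ gives $\pi^i=\pi^i_j\otimes\pi^{i,\perp}_j$ and $\omega^i=\omega^i_j+\omega_j^{i,\perp}$. Let $\mathrm{Vir}^i_j$ be the universal Virasoro vertex algebra generated by $\omega^i_j$. We use the following known facts.

\smallskip\noindent
(W1) The kernel on $\pi^i$ of the $j$-th screening operator, of either kind, is $\mathrm{Vir}^i_j\otimes\pi_j^{i,\perp}$. The intersection of these kernels is $\W^{k_i}(\g)$, with conformal vector $\omega^i$. See \cite[Chapter 15]{FBZ} and \cite{AF}.

\smallskip\noindent
(W2) Let $\mathbf M^i(\lambda,\lambda')$ be the Verma module over $\W^{k_i}(\g)$ with the same highest weight as $\pi^i(\lambda,\lambda')$, and $\mathbf L^i(\lambda,\lambda')$ its simple quotient. Two such highest weights agree exactly when the labels are conjugate under the simultaneous dot action. For dominant labels, $T^i(\lambda,\lambda')\simeq\mathbf L^i(\lambda,\lambda')$ and
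\[
\ch T^i(\lambda,\lambda')=\sum_{w\in W}\varepsilon(w)\ch\pi^i(\lambda,w\cdot\lambda'),
\]
see \cite{AF}.

\smallskip\noindent
(W3) The composition factors of $\mathbf M^i(\lambda,\lambda')$ have the form $\mathbf L^i(w\cdot\lambda,\lambda')$ with $w\in W$. This is the Kac--Kazhdan linkage principle, transported by the exact reduction functor of \cite{A1}. In particular, simple modules whose labels lie in different $W\times W$-orbits belong to different blocks.

\smallskip
The modules $\mathbf M^i(\lambda,\lambda')$ and $\pi^i(\lambda,\lambda')$ have the same composition factors. Indeed, Verma and Fock modules are isomorphic for generic momentum, and traces of monomials in the modes on graded pieces are polynomial in the momentum.

\subsection{The lattice $\Lambda$}\label{sec:lattice}
The form on $\Lambda\otimes\C=\h^m$ is the tensor product of $(\ ,\ )$ with a tridiagonal matrix. Its leading minors are $2,1$ for $r=2$ and $3,2,3,1$ for $r=3$, so $\Lambda$ is positive definite. For $F_4$ and $G_2$ the lattices $Q,\check Q$ are dual. Hence $\Lambda$ is even and unimodular of rank $8$, that is, $\Lambda\simeq E_8$. For $r=2$ we have
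\[
\langle l,l\rangle=|l_1|^2+|l_2-l_1|^2=\tfrac12|l_2|^2+\tfrac12|l_2-2l_1|^2.
\]
The first expression identifies $\Lambda$ with $D_{2n}$ in type $B_n$, and the second does so in type $C_n$.

Put $u=(u_1,\dots,u_m)$ and $\Lambda_j=\Lambda\cap(\C\alpha_j)^m$, so that $\Lambda$ is the direct sum of the subgroups $\Lambda_j$. If $\alpha_j$ is long, set $E_{j,1}=u\alpha_j$. If $\alpha_j$ is short, let $E_{j,1},\dots,E_{j,r}$ be
\begin{gather*}
(1,0)\alpha_j,\quad (1,2)\alpha_j\qquad(r=2),\\
(1,0,0,0)\alpha_j,\quad (1,3,1,0)\alpha_j,\quad (1,3,2,3)\alpha_j\qquad(r=3).
\end{gather*}
These vectors lie in $\Lambda_j$ and have square length $2$. Direct calculation gives
\begin{equation}\label{eq:roots}
\langle uh,l\rangle=(h,l_1)\quad(h\in\h),\qquad \sum_sE_{j,s}=u\alpha_j^\vee,\qquad\langle x,E_{j,s}\rangle=0,
\end{equation}
and $\langle E_{j,s},E_{j',s'}\rangle=r\delta_{s,s'}(\alpha_j,\alpha_{j'})$ when $\alpha_j,\alpha_{j'}$ are both short. Thus the $E_{j,s}$ form a system of simple roots of type $D_{n+1}$, $A_{2n-1}$, $E_6$, $D_4$ when $\g$ has type $B_n$, $C_n$, $F_4$, $G_2$, respectively. Folding defines a level one embedding
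\[
\phi\colon L_1(\g)\hookrightarrow V_\Lambda,\qquad \phi(e_j)=\sum_se^{E_{j,s}},\qquad\phi(h)=uh,
\]
whose image commutes with $x$.

Let $\pi^\kappa_\nu$ be the Fock module of weight $\nu$ over the Heisenberg algebra of $\h$ at level $\kappa$, graded so that its lowest weight is $(\nu,\nu+2\rho)/2\kappa$. Given $\nu$ and $l$, set $\lambda_i=l_i+d_i\nu$ and $\lambda_{m+1}=\nu$. Expanding and using $v_{i-1}+v_{i+1}=n_iv_i$, we find
\begin{equation}\label{eq:isometry}
\frac{|\nu|^2}{\kappa}+\langle l,l\rangle=\frac{|\lambda_1|^2}{\kappa+1}+\sum_{i=1}^m\frac{|v_{i+1}\lambda_i-v_i\lambda_{i+1}|^2}{v_iv_{i+1}}.
\end{equation}
For integral $\nu$, this isometry gives the decomposition under the diagonal Heisenberg algebra
\begin{equation}\label{eq:P}
\pi^\kappa_\nu\otimes V_\Lambda=\bigoplus_{\lambda\in\nu+Q}\pi^{\kappa+1}_\lambda\otimes\cP(\lambda,\nu),
\end{equation}
where
\[
\cP(\lambda,\nu)=\bigoplus_{\bl}\cF_\bl,\qquad \cF_\bl=\bigotimes_{i=1}^m\pi^i(\lambda_i,\lambda_{i+1}).
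\]
Here $\bl$ runs over the sequences with $\lambda_1=\lambda$, $\lambda_{m+1}=\nu$ and $\lambda_i\in d_i\nu+Q_i$. The space $\cP=\cP(0,0)$ is a vertex algebra, and each $\cP(\lambda,\nu)$ is a $\cP$-module.

From now on $V_\Lambda$ is graded by $L_0-x_{(0)}$, and \emph{weight} refers to the resulting conformal gradings. Polarize \eqref{eq:isometry} against the vector with labels $\lambda_i=\rho_i$, which has $\nu=\rho$ and $l=-x$. This shows that \eqref{eq:P} is an equality of graded spaces when $\cP(\lambda,\nu)$ is graded by $\sum_i\omega^i$. All weight spaces are finite-dimensional, and the weights are bounded below.

\subsection{Multiplicity spaces}
Since $k\notin\Q$, we have
\[
\V_\nu^k\otimes V_\Lambda=\bigoplus_{\lambda\in P^+\cap(\nu+Q)}\V^{k+1}_\lambda\otimes C(\lambda,\nu)
\]
for certain modules $C(\lambda,\nu)$ over the coset $C=C(0,0)$. The next proposition follows the argument of \cite{ACL}, which uses only the integrability of the second tensor factor.

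\begin{proposition}\label{prop:res}
\textup{(i)} Put $\sigma_j=e^{-\alpha_j}\otimes\phi(e_j)\in\cP(0,-\alpha_j)$, where $e^{-\alpha_j}$ is the generating vector of $\pi^\kappa_{-\alpha_j}$. Then $C\simeq\bigcap_j\ker(\sigma_j)_{(0)}\subset\cP$ as graded vertex algebras.\\
\textup{(ii)} $C(\lambda,\nu)$ has a resolution by graded $C$-modules whose $p$-th term is $\bigoplus_{\ell(w)=p}\cP(\lambda,w\cdot\nu)$.\\
\textup{(iii)} Put $\mathbf T_\bl=\bigotimes_iT^i(\lambda_i,\lambda_{i+1})$. Then $\ch C(\lambda,\nu)=\sum_\bl\ch\mathbf T_\bl$, summed over the dominant sequences $\bl$ occurring in $\cP(\lambda,\nu)$.
\end{proposition}
\begin{proof}
Let $N$ be the unipotent group of $\mathfrak n_+$ and $\mathcal B$ its $\beta\gamma$-system. Let $H^\bullet$ denote semi-infinite cohomology of $\mathfrak n_+[t^{\pm1}]$ with the trivial character. Recall from \cite{FF,ACL} that $\V^k_\nu$ has a resolution by Wakimoto modules with terms $\bigoplus_{\ell(w)=p}\mathcal B\otimes\pi^\kappa_{w\cdot\nu}$. For $\nu=0$, the first differential is given by the zero modes of $e_j^R\otimes e^{-\alpha_j}$, where $e_j^R$ comes from the right action of $N$. Moreover $H^p(\mathcal B)=\delta_{p,0}\C$. Consequently $H^p(\V_\lambda^{k+1})=\bigoplus_{\ell(w)=p}\pi^{\kappa+1}_{w\cdot\lambda}$.

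Let $a^*_\alpha\in\mathcal B$ be the exponential coordinates on $N$. The automorphism
\[
\exp\Big(-\sum_{\alpha>0}\big(a_\alpha^*\otimes\phi(e_\alpha)\big)_{(0)}\Big)
\]
of $\mathcal B\otimes V_\Lambda$ is the gauge transformation by the tautological $N$-valued field. It fixes the diagonal Cartan currents, takes the diagonal $\mathfrak n_+$-currents to those of $\mathcal B$, and takes $e_j^R$ to $e_j^R+\phi(e_j)$. Hence
\[
H^p(\mathcal B\otimes\pi_\nu^\kappa\otimes V_\Lambda)=\delta_{p,0}\,\pi_\nu^\kappa\otimes V_\Lambda,
\]
compatibly with the vertex algebra and module structures. As $e^R_j$ acts by zero on $H^0(\mathcal B)$, the screening operators induce $(\sigma_j)_{(0)}$. We conclude that the complex with terms $\bigoplus_{\ell(w)=p}\pi^\kappa_{w\cdot\nu}\otimes V_\Lambda$ has cohomology
\[
H^p(\V^k_\nu\otimes V_\Lambda)=\bigoplus_{\lambda}\bigoplus_{\ell(w)=p}\pi^{\kappa+1}_{w\cdot\lambda}\otimes C(\lambda,\nu).
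\]
Taking the multiplicity space of $\pi_\lambda^{\kappa+1}$ for dominant $\lambda$ gives (i) and (ii).

For (iii), put $A_i(\lambda,\lambda')=\sum_w\varepsilon(w)\ch\pi^i(\lambda,w\cdot\lambda')$. By \eqref{eq:h}, this is skew under the dot action in each argument. Therefore
\begin{multline}\label{eq:telescope}
\sum_{\lambda_i}\ch\pi^{i-1}(\lambda_{i-1},\lambda_i)\,A_i(\lambda_i,\lambda_{i+1})\\
=\sum_{\lambda_i\text{ dominant}}A_{i-1}(\lambda_{i-1},\lambda_i)\,A_i(\lambda_i,\lambda_{i+1}).
\end{multline}
The cosets $d_i(w\cdot\nu)+Q_i$ do not depend on $w$, because $d_iQ\subset Q_i$. Apply \eqref{eq:telescope} for $i=m,\dots,2$ to the Euler characteristic of the resolution, and use (W2).
\end{proof}

\section{Commuting $\W$-algebras}

\subsection{Rank one}\label{sec:rankone}
We apply the definitions of Section \ref{sec:W} to $\mathfrak{sl}_2$, with a pair $(t,t')$ of irrational ratio in place of $(v_i,v_{i+1})$. An integer $a$ stands for the label $a\alpha$, where $\alpha$ is the simple root.

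An \emph{insertion} replaces neighbours $t,t'$ in a sequence by $t,t'',t'$, where $t''=t+t'$. Let $(t_0,\dots,t_{n+1})$ be obtained from a pair of irrational ratio by $n$ insertions. Put
\[
\cX_b=\bigoplus_{\substack{\ba\in\Z^{n+2}\\ a_0=0,\ a_{n+1}=b}}\ \bigotimes_{i=0}^n\pi^i(a_i,a_{i+1}),
\]
and let $e^{\ba}$ denote the generating vector of the summand $\ba$. We write $\ba\le0$ if all entries are non-positive, and $\ba<0$ if in addition $\ba\ne0$. The identity
\[
\frac{(t''a-ta'')^2}{tt''}+\frac{(t'a''-t''a')^2}{t''t'}=\frac{(t'a-ta')^2}{tt'}+(a''-a-a')^2
\]
shows that an insertion replaces $\cX_b$ by $\cX_b\otimes V_{\Z E}$, where $E$ has square length $2$. The vector $e^\ba\otimes e^{cE}$ has inserted label $a+a'+c$, and $e^{cE}$ has weight $c^2-c$.

Thus $\cX_b$ is the tensor product of the Fock module with labels $(0,b)$ for the original pair and of $V_{\Z E_1}\otimes\dots\otimes V_{\Z E_n}$. In particular, $\cX_0$ is a vertex algebra acting on $\cX_b$. The roots $E_s$ have non-negative labels. Let $e^\xi\in\cX_{-1}$ be the generating vector of the first tensor factor. All labels of $\xi$ except $a_0$ are negative.

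The following is a free field form of the Urod embedding of \cite{BFL}. The exponential correction to the Virasoro vectors also appears in the modified regular representation of \cite{FS}.

\begin{lemma}\label{lem:one}
Let $(\pi,\omega)$ be the Heisenberg algebra of $(t,t')$, and let $\omega',\omega''\in\pi\otimes V_{\Z E}$ be the Virasoro vectors of $(t,t'')$ and $(t'',t')$. There is a current $\beta\in\pi$ such that $g=\exp((\beta\otimes e^E)_{(0)})$ has the following properties.\\
\textup{(i)} $g$ fixes $e^{(a,a')}\otimes e^E$, and
\[
g\big(e^{(a,a')}\otimes1\big)=e^{(a,a')}\otimes\Big(1-\frac{t'a-ta'}{t''}\,e^E\Big).
\]
\textup{(ii)} The vectors $\omega'+e^{-E}$ and $\omega''-e^{-E}$ are commuting Virasoro vectors. Their images under $g^{-1}$ have the form $\omega\otimes(c+c'e^E)+1\otimes U$ with $c,c'\in\C$ and $U\in V_{\Z E}$.
\end{lemma}
\begin{proof}
The operator $(\beta\otimes e^E)_{(0)}$ preserves weights and raises the lattice degree, so it is locally nilpotent. It sends $e^{(a,a')}\otimes 1$ to $\beta_{(0)}e^{(a,a')}\otimes e^E$ and kills the latter vector. This gives (i) for a suitable normalization of $\beta$.

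Put $f=e^{-E}$, normalized by $f_{(1)}e^E=1$. It has regular OPE with itself and is primary of weight one for both $\omega'$ and $\omega''$. Together with $\partial=\omega'_{(0)}+\omega''_{(0)}$, this gives the first assertion of (ii).

The exponent $\xi$ has labels $(0,-1,-1)$. Write $\xi=\xi'+\xi''$ according to the two Heisenberg factors. In terms of momenta,
\[
\xi'=(t\alpha,0),\qquad\xi''=(0,t\alpha),\qquad E=(-t\alpha,t'\alpha).
\]
For $S=e^{\xi+E}+ce^\xi$ and $\tau=\omega'+f$, we have
\[
\tau_{(0)}S=(c\xi'-E)_{(-1)}e^\xi,\qquad\tau_{(1)}S=(1+c)e^\xi,\qquad\tau_{(p)}S=0\quad(p\ge2).
\]
Hence $S_{(0)}\tau=-\tau_{(0)}S+\partial\tau_{(1)}S$ vanishes for $c=-t''/t$. Also $S_{(0)}(\omega'+\omega'')=0$, since $S$ is primary of weight one. For this value of $c$, part (i) gives $S=c\,g(e^\xi)$. So $g^{-1}$ takes both Virasoro vectors into $\ker e^\xi_{(0)}=\mathrm{Vir}\otimes V_{\Z E}$. Every weight two vector of this algebra has the stated form.
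\end{proof}

\begin{proposition}\label{prop:rankone}
There are commuting Virasoro vectors $\tom^0,\dots,\tom^n\in\cX_0$ of weight two and a vector $S\in\cX_{-1}$ of weight one such that $S_{(0)}\tom^i=0$ for all $i$, and
\[
\tom^i\in\omega^i+\sum_{\ba<0}\C e^\ba,\qquad S\in\sum_{\ba\le0}\C e^\ba.
\]
The coefficients of $e^\xi$ and of all $e^{\xi+E_s}$ in $S$ are non-zero.
\end{proposition}
\begin{proof}
For $n=0$, take $\omega^0$ and $e^\xi$. Suppose that the vectors are given, and make an insertion between $t_i$ and $t_{i+1}$.

Every $e^\ba$ occurring in $\tom^i$ satisfies $(a_i,a_{i+1})\ne(0,0)$. Otherwise choose a maximal $\ba<0$ for which this fails. Then $\ba$ is not a sum of two occurring exponents, and $e^\ba$ commutes with $\omega^i$. So $\tom^i_{(1)}\tom^i$ has no component at $\ba$, contradicting $\tom^i_{(1)}\tom^i=2\tom^i$.

Substitute $\tom^i$ for $\omega$ in the two vectors $\omega\otimes(c+c'e^E)+1\otimes U$ of Lemma \ref{lem:one}. Together with the $\tom^{i'}$ for $i'\neq i$, this gives $n+2$ commuting Virasoro vectors in $\cX_0\otimes V_{\Z E}$, all killed by $(S\otimes1)_{(0)}$. Apply $g$ to them and to $S\otimes 1$.

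The free field terms of the two new vectors become $\omega'+e^{-E}$ and $\omega''-e^{-E}$. The other $\omega^{i'}$ are fixed. Every remaining term is a multiple of $e^\ba\otimes1$ or $e^\ba\otimes e^E$, where $e^\ba$ occurred before. By Lemma \ref{lem:one} (i) and the observation above, the second kind appears only if $a_i+a_{i+1}\le-1$. Thus all labels remain non-positive.

The old coefficients of $S$ are unchanged. The coefficient of $e^{\xi+E}$ is that of $e^\xi$ multiplied by $-(t_{i+1}a_i-t_ia_{i+1})/(t_i+t_{i+1})$, where $\ba$ denotes the labels of $\xi$. It is non-zero since $a_{i+1}<0$ and $t_i/t_{i+1}\notin\Q$.
\end{proof}

\subsection{Higher rank}
Let $\Gamma$ be the monoid of those $\gamma\in\Lambda$ for which $\gamma_1=0$ and every $\gamma_i$ is a non-positive combination of the $\alpha_j$. Its faces $\Gamma_j=\Gamma\cap\Lambda_j$ meet each other only in $0$. For $\gamma\in\Gamma$ we have the summands
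\[
\cF_{(\gamma,0)}\subset\cP,\qquad\cF_{(\gamma,-\alpha_j)}\subset\cP(0,-\alpha_j).
\]
The sum $\cP^-=\bigoplus_{\gamma\in\Gamma}\cF_{(\gamma,0)}$ is a subalgebra of $\cP$. Its projection onto the component $\gamma=0$, which is $\bigotimes_i\pi^i$, is a homomorphism.

Fix $j$. Put $t_i=rv_i$ if $\alpha_j$ is short and $i$ is odd, and $t_i=v_i$ otherwise. By inspection, $(t_0,\dots,t_{m+1})$ arises from $(t_0,t_{m+1})$ by insertions. For example, the short root of $G_2$ gives
\[
(1,\ 3\kappa+3,\ 3\kappa+2,\ 6\kappa+3,\ 3\kappa+1,\ 3\kappa).
\]
By \eqref{eq:isometry}, $\cX_b$ is the part of $\pi^\kappa_{b\alpha_j}\otimes V_\Lambda$ in the direction of $\alpha_j$. Here $\lambda_i=a_i\alpha_j$ for odd $i$ and $\lambda_i=a_i\alpha_j^\vee$ for even $i$, and the gradings agree where $a_1=0$. Under this identification $e^\xi=e^{-\alpha_j}\otimes1$ and $\Lambda_j=\bigoplus_s\Z E_s$. The $E_{j,s}$ are roots with non-negative labels, so they are among the $E_s$. By \eqref{eq:roots}, the remaining $E_s$ have first component zero.

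Take the components with $a_1=0$ of the vectors in Proposition \ref{prop:rankone}. This preserves their relations, since all their terms have $a_1\le0$. We obtain commuting Virasoro vectors $\tom^i_j$ for $1\le i\le m$, and a vector $S_j^\circ\in\cP(0,-\alpha_j)$ whose zero mode kills them. All are supported on $\Gamma_j$. The component of $\tom^i_j$ at $0$ is $\omega^i_j$, and every $e^{-\alpha_j}\otimes e^{E_{j,s}}$ has non-zero coefficient in $S_j^\circ$.

To combine these solutions for the different $j$, we use the cohomology of Lie conformal algebras \cite{BKV}. For $I\subset\{1,\dots,m\}$, let $\mathfrak V_I$ be the direct sum of the centerless Virasoro conformal algebras indexed by $I$. It acts on $\cF_\bl$ through the $\omega^i$, and we omit $I$ when it is the whole set. The basic cohomology $\widetilde H^\bullet(\mathfrak V_I,-)$ is the continuous cohomology of the direct sum of $|I|$ copies of the Lie algebra spanned by $L_p$, $p\ge-1$. The reduced cohomology $H^\bullet$ is that of the quotient complex by $\partial$. For $p\ge1$ there is an exact sequence
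\begin{equation}\label{eq:les}
\widetilde H^p\rightarrow H^p\rightarrow\widetilde H^{p+1}.
\end{equation}

\begin{lemma}\label{lem:vanish}
Let $\gamma\in\Gamma$.\\
\textup{(i)} $H^2(\mathfrak V,\cF_{(\gamma,0)})=0$ if $\gamma\notin\bigcup_j\Gamma_j$.\\
\textup{(ii)} $H^1(\mathfrak V,\cF_{(\gamma,-\alpha_j)})=0$ if $\gamma\notin\Gamma_j$.\\
\textup{(iii)} $\widetilde H^1(\mathfrak V_I,\cF_{(\gamma,0)})=0$ if $|I|=m-1$ and $\gamma\notin\bigcup_j\Gamma_j$.
\end{lemma}
\begin{proof}
Consider first a single Fock module of lowest weight $h$. The operator $L_0$ acts trivially on its basic cohomology, and its eigenvalues on cochains lie in $h-1+\Z_{\ge0}$. So the cohomology vanishes unless $h\in\Z_{\le1}$. If the momentum is non-zero, then $L_{-1}$ is injective and $\widetilde H^0=0$.

Call $i$ \emph{active} for $\bl$ if $(\lambda_i,\lambda_{i+1})\neq(0,0)$. By the K\"unneth formula, $\widetilde H^p(\mathfrak V_I,\cF_\bl)\ne0$ implies that $I$ contains at most $p$ active indices, and that $h^i(\lambda_i,\lambda_{i+1})\in\Z_{\le1}$ for all $i\in I$.

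We need two consequences of \eqref{eq:h}. First, let $\lambda\ne0$ be a non-positive element of $Q_{i+1}$. Then
\[
h^i(0,\lambda)=\frac{v_i}{2v_{i+1}}(\lambda,\lambda+2\rho_{i+1})-(\lambda,\rho_i),
\]
and $-(\lambda,\rho_i)$ is the height of $-\lambda$. As $v_i/v_{i+1}$ is irrational, this weight lies in $\Z_{\le1}$ only if $-\lambda$ is a simple root of $Q_{i+1}$. The same holds with the two labels interchanged. Second, the labels $-\alpha_j,-\alpha_{j'}^\vee$, in either order, give the weight $2-(\alpha_j,\alpha_{j'}^\vee)$. This is at least $2$ for $j\ne j'$.

Suppose that $\gamma\ne0$ and that the group in (i) is non-zero. By \eqref{eq:les} there are at most three active indices, so $\gamma$ has one non-zero entry or two adjacent ones. By the first observation these are negatives of simple roots. By the second they belong to the same $j$.

If the group in (ii) is non-zero, there are at most two active indices, and $m$ is one of them. So only $\gamma_m$ can be non-zero, and the two observations give $\gamma\in\Gamma_j$.

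If the group in (iii) is non-zero and $\gamma\ne0$, there are again at most two active indices. So $\gamma$ has a single non-zero entry. One of the two active indices lies in $I$, and the first observation applies.
\end{proof}

\begin{proposition}\label{prop:lift}
There are a graded homomorphism $\iota\colon\bW\to\cP^-$ and weight one vectors $S_j\in\bigoplus_{\gamma\in\Gamma}\cF_{(\gamma,-\alpha_j)}$ with the following properties.\\
\textup{(i)} The component of $\iota$ at $\gamma=0$ is the Miura embedding \textup{(W1)}.\\
\textup{(ii)} The part of $S_j$ supported on $\Gamma_j$ is $S_j^\circ$.\\
\textup{(iii)} $(S_j)_{(0)}$ vanishes on $\iota(\bW)$.
\end{proposition}
\begin{proof}
We solve three systems of equations by induction on the height of $-\gamma$. The equations are homogeneous, so we may choose all solutions homogeneous. The resulting sums are finite because weight spaces are finite-dimensional.

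First we construct commuting Virasoro vectors $\tom^i=\sum_\gamma\tom^i_\gamma$ with $\tom^i_0=\omega^i$. For $\gamma\ne0$, the component at $\gamma$ of the required $\lambda$-bracket relations is
\[
d\tom_\gamma=-\sum_{\gamma'+\gamma''=\gamma,\ \gamma',\gamma''\ne0}[\tom_{\gamma'}{}_\lambda\tom_{\gamma''}],
\]
where $\tom_\gamma=(\tom^i_\gamma)_i$ is viewed as a reduced $1$-cochain of $\mathfrak V$. If the earlier equations hold, the right-hand side is a $2$-cocycle by the Jacobi identity. On the face $\Gamma_j$ the equations involve only that face, and they are solved by $\tom_j^i+\omega_j^{i,\perp}$. For all other $\gamma$ they can be solved by Lemma \ref{lem:vanish} (i).

Next we solve $(S_j)_{(0)}\tom^i=0$ for all $i$. The component at $\gamma$ asks that a reduced $1$-cocycle, formed from earlier terms, be the coboundary of the component of $S_j$ at $\gamma$. We take $S_j^\circ$ on $\Gamma_j$ and use Lemma \ref{lem:vanish} (ii) elsewhere.

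Now fix $i$, and let $\mathcal K_i\subset\cP^-$ be the commutant of the $\tom^{i'}$ with $i'\neq i$. A maximal non-zero component of an element of $\mathcal K_i$ is killed by $\omega^{i'}_{(0)}$ for all $i'\ne i$. Hence it has $\gamma=0$ and lies in $\pi^i$. So projection to $\gamma=0$ is an injective homomorphism $\mathcal K_i\to\pi^i$.

We claim that its image contains $\W^{k_i}(\g)$. A homogeneous $w\in\W^{k_i}(\g)$ lies in $\mathrm{Vir}^i_j\otimes\pi_j^{i,\perp}$ for each $j$. Substituting $\tom^i_j$ for $\omega^i_j$ gives a lift of $w$ satisfying the commutant equations on $\Gamma_j$. At any other $\gamma$ the obstruction to extending these lifts lies in the group of Lemma \ref{lem:vanish} (iii), which is zero. This proves the claim.

We thus obtain homomorphisms $\iota_i\colon\W^{k_i}(\g)\to\mathcal K_i$ with $\iota_i(\omega^i)=\tom^i$. A vector commuting with the conformal vector of a subalgebra commutes with the whole subalgebra. Hence the images of the $\iota_i$ commute, and they define $\iota$.

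Finally, $(S_j)_{(0)}\iota_i(w)$ is killed by $\tom^{i'}_{(0)}$ for $i'\neq i$. If it were non-zero, a maximal component would again have $\gamma=0$. But the component of $S_j$ at $0$ is a multiple of the $j$-th screening current of $\pi^m$, whose zero mode kills $w$. This proves (iii).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

We let $\bW$ act on all $\cP(\lambda,\nu)$ through $\iota$.

\begin{lemma}\label{lem:kernel}
Let $\lambda,\nu\in P^+$ with $\lambda\in\nu+Q$. Let $K$ be the kernel of a graded $\bW$-homomorphism $\cP(\lambda,\nu)\to\bigoplus_j\cP(\lambda,s_j\cdot\nu)$. Then $\ch K\ge\ch C(\lambda,\nu)$. If equality holds, then $K\simeq\bigoplus_\bl\mathbf T_\bl$, with $\bl$ as in Proposition \ref{prop:res} \textup{(iii)}.
\end{lemma}
\begin{proof}
Filter these modules by the total height of the labels. The filtration is finite on each weight space. By Proposition \ref{prop:lift} (i) it is $\bW$-stable, and its graded pieces are sums of modules $\cF_{\bl'}$ with the Miura action. So each $\mathbf T_\bl$ is a composition factor of $\cP(\lambda,\nu)$.

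Suppose that $\mathbf T_\bl$ occurs in some $\cF_{\bl'}$ with $\lambda_1'=\lambda$. By (W2) and (W3), $\lambda_i'=w_i\cdot\lambda_i$ for some $w_i\in W$ with $w_1=1$. Moreover $h^i(\lambda'_i,\lambda'_{i+1})\le h^i(\lambda_i,\lambda_{i+1})$. By \eqref{eq:h}, this says
\[
\big(w_i(\lambda_i+\rho_i),w_{i+1}(\lambda_{i+1}+\rho_{i+1})\big)\ge(\lambda_i+\rho_i,\lambda_{i+1}+\rho_{i+1}).
\]
Both vectors on the right are strictly dominant, so $w_i=w_{i+1}$. Hence $\bl'=\bl$. In particular $\mathbf T_\bl$ does not occur in $\cP(\lambda,s_j\cdot\nu)$, and so it occurs in $K$.

The inequality now follows from Proposition \ref{prop:res} (iii). In the case of equality, the $\mathbf T_\bl$ are all the composition factors of $K$, each with multiplicity one. They lie in distinct blocks by (W3), so $K$ is their direct sum.
\end{proof}

\begin{lemma}\label{lem:bottom}
There is $z\in\Lambda\otimes\Q$, orthogonal to all $E_{j,s}$, such that for every $j$
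\[
S_j=\sum_sc_{j,s}\,e^{-\alpha_j}\otimes e^{E_{j,s}}+(\text{terms of positive }z_{(0)}\text{-degree}),\qquad c_{j,s}\ne0.
\]
\end{lemma}
\begin{proof}
Consider a non-zero component of $S_j\in\pi^\kappa_{-\alpha_j}\otimes V_\Lambda$ with lattice degree $l$. Then $l_i=\gamma_i+d_i\alpha_j$ for some $\gamma\in\Gamma$, and in particular $l_1=\alpha_j$. As $S_j$ has weight one and $e^{-\alpha_j}$ has weight zero,
\[
\langle x,l\rangle\ge\tfrac12\langle l,l\rangle-1\ge0.
\]
Suppose $\langle x,l\rangle=0$. Then $l$ is a root of $\Lambda$, and the component is a multiple of $e^{-\alpha_j}\otimes e^l$. If $\alpha_j$ is long, then $\langle l,E_{j,1}\rangle=2$ by \eqref{eq:roots}, so $l=E_{j,1}$.

To treat short roots, define $y\in\Lambda\otimes\Q$ as follows. If $\alpha_{j'}$ is short, $y$ is orthogonal to $\Lambda_{j'}$. If $\alpha_{j'}$ is long, $y$ is orthogonal to $E_{j',1}$ and has product $-1$ with $\alpha_{j'}$ placed in any position $i\ge2$.

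Let $\alpha_j$ be short. The coefficients of the long simple roots in $l$ are non-positive. So $\langle y,l\rangle>0$ unless $l$ lies in the sum of the $\Lambda_{j'}$ with $\alpha_{j'}$ short. For $r=3$, this sum is $\Lambda_j=\bigoplus_s\Z E_s$. For $r=2$, it is the orthogonal sum of the two root lattices spanned by the $E_{j',1}$ and by the $E_{j',2}$. In both cases, its only roots with $l_1=\alpha_j$ are the $E_{j,s}$.

Since there are finitely many components, $z=x+\epsilon y$ has the required property for small rational $\epsilon>0$. The $c_{j,s}$ are coefficients of $S_j^\circ$, and are therefore non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The $E_{j,s}$ are linearly independent. After applying an element of the maximal torus of $\operatorname{Aut}V_\Lambda$ to $\iota$ and to the $S_j$, we may therefore assume that all $c_{j,s}=1$. Below, \emph{degree} means the eigenvalue of $z_{(0)}$. The part of $S_j$ of lowest degree is then $\sigma_j$.

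Consider the vertex algebra
\[
\mathcal R=\bigcap_j\ker(S_j)_{(0)}\subset\cP.
\]
It contains $\iota(\bW)$, and $\ch\mathcal R\ge\ch C$ by Lemma \ref{lem:kernel}. Let $\operatorname{gr}\mathcal R$ be the span of the lowest degree components of its elements. It has the same character as $\mathcal R$, and it lies in $\bigcap_j\ker(\sigma_j)_{(0)}=C$. Hence
\begin{equation}\label{eq:gr}
\operatorname{gr}\mathcal R=C.
\end{equation}

The current $z$ is orthogonal to the $E_{j,s}$, so it lies in $C$. By \eqref{eq:gr} there is a weight one vector $\widetilde z\in\mathcal R$ such that $\widetilde z-z$ is a sum of terms of positive degree. Let $a$ be the lowest of these, of degree $d$. The zero mode $a_{(0)}$ preserves weights and raises degrees, so it is locally nilpotent on every $\cP(\lambda,\nu)$. Since $[a_{(0)},z_{(0)}]=-d\,a_{(0)}$, conjugation by $\exp(a_{(0)}/d)$ removes the term $a_{(0)}$ from $\widetilde z_{(0)}$, and otherwise changes only terms of higher degree.

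The weight one space of $\cP$ is finite-dimensional. Repeating this step, we obtain a weight preserving automorphism $G$ of $\cP$ with
\[
G\,\widetilde z_{(0)}\,G^{-1}=z_{(0)}.
\]
It acts compatibly on all $\cP(\lambda,\nu)$, and $G-1$ raises degrees. Now $G(\mathcal R)$ is stable under $z_{(0)}$, so
\[
G(\mathcal R)=\operatorname{gr}G(\mathcal R)=\operatorname{gr}\mathcal R=C.
\]
Thus $G\circ\iota$ embeds $\bW$ into $C\subset V^k(\g)\otimes V_\Lambda$.

By Proposition \ref{prop:res} (ii), $C(\lambda,\nu)$ is the kernel of a homomorphism of $C$-modules $\cP(\lambda,\nu)\to\bigoplus_j\cP(\lambda,s_j\cdot\nu)$. Conjugating by $G$, we may apply the equality case of Lemma \ref{lem:kernel}. This gives $C(\lambda,\nu)\simeq\bigoplus_\bl\mathbf T_\bl$, which is the stated decomposition.

Finally, let $\Omega$ be the conformal vector of $V^{k+1}(\g)\otimes\bW$. The operator $\Omega_{(1)}$ is semisimple by the decomposition. By \eqref{eq:P} and the triangularity of $\iota$, its generalized eigenspaces are the weight spaces, with the weights as eigenvalues. So $\Omega_{(1)}=L_0-x_{(0)}$. The operator $\partial-\Omega_{(0)}$ commutes with $V^{k+1}(\g)\otimes\bW$ and raises weights by one. It vanishes, since $V^k(\g)\otimes V_\Lambda$ is a direct sum of pairwise non-isomorphic simple modules.
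\end{proof}

\section{Proof of Theorem \ref{thm:adm}}\label{sec:proof2}

The modules $\mathbf M^i(\lambda,\lambda')$ and $\mathbf L^i(\lambda,\lambda')$ are defined whenever $v_iv_{i+1}\ne0$. Let $M$ be a graded module over $\h$ and $\bW$ with finite-dimensional weight spaces. We write $[M]$ for the formal sum of its graded composition factors. It is determined by the traces, on the joint eigenspaces of $\h$ and the grading, of monomials in the modes of $\bW$. For $\lambda,\nu\in Q$ put
\[
\chi(\lambda,\nu)=\sum_\bl\prod_{i=1}^m[\mathbf M^i(\lambda_i,\lambda_{i+1})],
\]
where $\lambda_1=\lambda$, $\lambda_{m+1}=\nu$ and $\lambda_i\in Q_i$. For irrational $k$, Proposition \ref{prop:res} (ii) and the filtration in the proof of Lemma \ref{lem:kernel} give
\begin{equation}\label{eq:class}
[\V^k_\nu\otimes V_\Lambda]=\sum_{\lambda\in Q\cap P^+}\ch\V_\lambda^{k+1}\sum_{w\in W}\varepsilon(w)\,\chi(\lambda,w\cdot\nu),\qquad\nu\in Q\cap P^+.
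\end{equation}
Here the characters of affine modules also record the action of $\h$.

Start with a transcendental level $k$. The principal $\W$-algebra has an integral form over polynomials in the level, see \cite[Section 2.2]{CN}, and this form is defined over $\Q$. The images of its finitely many generators involve finitely many coefficients. So our embedding is defined over a finitely generated $\Q$-algebra $R\subset\C$ containing $k$ and the $v_i^{-1}$. The trace identities expressing \eqref{eq:class} are identities in $R$. By Chevalley's theorem, all but finitely many complex numbers are images of $k$ under homomorphisms $R\to\C$. At each such level we obtain a homomorphism
\[
V^{k+1}(\g)\otimes\bW\rightarrow V^k(\g)\otimes V_\Lambda
\]
for which \eqref{eq:class} holds.

Suppose that such a level is admissible, with $\kappa=p/q$, so that $p>(\rho,\vartheta)$. The recursion for $v_i$ shows that consecutive integers $qv_i$ are coprime, and that $qv_i\equiv\pm q\pmod r$ for even $i$. Moreover $qv_i\ge p$ for odd $i$, while $qv_i\ge rp>(\check\rho,\vartheta)$ for even $i$. Hence all $k_i$ are non-degenerate admissible.

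Let $\widehat W=W\ltimes\check Q$ if $(q,r)=1$, and $\widehat W=W\ltimes Q$ otherwise. Extend the dot action on labels with index $i$ by letting a translation $\beta$ act as $\lambda\mapsto\lambda+qv_i\beta$. This action preserves $Q_i$, and $\mathcal A_i$ is a set of representatives of the free orbits. The module $\mathbf M^i(\lambda,\lambda')$ is unchanged by the simultaneous action on its two labels. For $\lambda\in\mathcal A_i$ and $\lambda'\in\mathcal A_{i+1}$, the module $\mathbf L^i(\lambda,\lambda')$ belongs to the minimal series, and
\[
[\mathbf L^i(\lambda,\lambda')]=\sum_{w\in\widehat W}\varepsilon(w)[\mathbf M^i(\lambda,w\cdot\lambda')]
\]
by \cite{FKW,A1}. By \cite{KW},
\[
\ch L_k(\g)=\sum_{w\in\widehat W,\ w\cdot0\in P^+}\varepsilon(w)\ch\V^k_{w\cdot0},
\]
where $\widehat W$ acts with index $m+1$. The same formula, with index $1$, holds for $L_{k+1}(\lambda)$ with $\lambda\in\mathcal A_1$.

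Combining this with \eqref{eq:class}, we get
\[
[L_k(\g)\otimes V_\Lambda]=\sum_{\lambda\in Q\cap P^+}\ch\V^{k+1}_\lambda\sum_{w\in\widehat W}\varepsilon(w)\,\chi(\lambda,w\cdot0).
\]
As $\kappa>0$, the form \eqref{eq:isometry} is positive definite, so these sums are finite in each weight. We may therefore repeat the rearrangement \eqref{eq:telescope} with $\widehat W$ in place of $W$. The resulting coefficient of $\ch\V_\lambda^{k+1}$ is skew under $\widehat W$ as a function of $\lambda$. Hence
\[
[L_k(\g)\otimes V_\Lambda]=\sum_{\lambda_i\in\mathcal A_i}\ch L_{k+1}(\lambda_1)\prod_{i=1}^m[\mathbf L^i(\lambda_i,\lambda_{i+1})],\qquad\lambda_{m+1}=0.
\]
This determines the composition factors of $L_k(\g)\otimes V_\Lambda$ over $V^{k+1}(\g)\otimes\bW$.

An admissible or minimal series module has the least conformal weight in its linkage class. So the only such composition factor of $V^{k+1}(\g)$ or of $\W^{k_i}(\g)$ is the simple quotient, which occurs once. It follows that the images of these algebras in $L_k(\g)\otimes V_\Lambda$ are simple. Ordinary $L_{k+1}(\g)$-modules are completely reducible \cite{A3}, and the $\W_{k_i}(\g)$ are rational \cite{A2}. Therefore $L_k(\g)\otimes V_\Lambda$ is the direct sum of its composition factors. This proves Theorem \ref{thm:adm}. \qed

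\begin{thebibliography}{FKW}
\bibitem[A1]{A1} T. Arakawa, \emph{Representation theory of $\W$-algebras}, Invent. Math. 169 (2007).
\bibitem[A2]{A2} T. Arakawa, \emph{Rationality of $W$-algebras: principal nilpotent cases}, Ann. of Math. 182 (2015).
\bibitem[A3]{A3} T. Arakawa, \emph{Rationality of admissible affine vertex algebras in the category $\mathcal O$}, Duke Math. J. 165 (2016).
\bibitem[ACF]{ACF} T. Arakawa, T. Creutzig and B. Feigin, \emph{Urod algebras and translation of $W$-algebras}, Forum Math. Sigma 10 (2022).
\bibitem[ACL]{ACL} T. Arakawa, T. Creutzig and A. Linshaw, \emph{$W$-algebras as coset vertex algebras}, Invent. Math. 218 (2019).
\bibitem[AF]{AF} T. Arakawa and E. Frenkel, \emph{Quantum Langlands duality of representations of $\W$-algebras}, Compos. Math. 155 (2019).
\bibitem[AKS]{AKS} P. Argyres, A. Kapustin and N. Seiberg, \emph{On S-duality for non-simply-laced gauge groups}, J. High Energy Phys. 06 (2006), 043.
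\bibitem[BKV]{BKV} B. Bakalov, V. Kac and A. Voronov, \emph{Cohomology of conformal algebras}, Comm. Math. Phys. 200 (1999).
\bibitem[BFL]{BFL} M. Bershtein, B. Feigin and A. Litvinov, \emph{Coupling of two conformal field theories and Nakajima--Yoshioka blow-up equations}, Lett. Math. Phys. 106 (2016), arXiv:1310.7281.
\bibitem[CG]{CG} T. Creutzig and D. Gaiotto, \emph{Vertex algebras for S-duality}, Comm. Math. Phys. 379 (2020).
\bibitem[CGL]{CGL} T. Creutzig, N. Genra and A. Linshaw, \emph{Ordinary modules for vertex algebras of $\mathfrak{osp}_{1|2n}$}, J. Reine Angew. Math. 817 (2024).
\bibitem[CL]{CL} T. Creutzig and A. Linshaw, \emph{Trialities of orthosymplectic $\W$-algebras}, Adv. Math. 409 (2022).
\bibitem[CN]{CN} T. Creutzig and S. Nakatsuka, \emph{Cosets from equivariant $\W$-algebras}, arXiv:2206.00194.
\bibitem[FF]{FF} B. Feigin and E. Frenkel, \emph{Affine Kac--Moody algebras and semi-infinite flag manifolds}, Comm. Math. Phys. 128 (1990).
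\bibitem[FGu]{FGu} B. Feigin and S. Gukov, \emph{$\mathrm{VOA}[M_4]$}, J. Math. Phys. 61 (2020).
\bibitem[FBZ]{FBZ} E. Frenkel and D. Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.
\bibitem[FGa]{FGa} E. Frenkel and D. Gaiotto, \emph{Quantum Langlands dualities of boundary conditions, $D$-modules, and conformal blocks}, Commun. Number Theory Phys. 14 (2020).
\bibitem[FKW]{FKW} E. Frenkel, V. Kac and M. Wakimoto, \emph{Characters and fusion rules for $W$-algebras via quantized Drinfeld--Sokolov reduction}, Comm. Math. Phys. 147 (1992).
\bibitem[FS]{FS} I. Frenkel and K. Styrkas, \emph{Modified regular representations of affine and Virasoro algebras, VOA structure and semi-infinite cohomology}, Adv. Math. 206 (2006).
\bibitem[GKO]{GKO} P. Goddard, A. Kent and D. Olive, \emph{Unitary representations of the Virasoro and super-Virasoro algebras}, Comm. Math. Phys. 103 (1986).
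\bibitem[KW]{KW} V. Kac and M. Wakimoto, \emph{Modular invariant representations of infinite-dimensional Lie algebras and superalgebras}, Proc. Nat. Acad. Sci. USA 85 (1988).
\end{thebibliography}

\end{document}
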